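\documentclass[leqno,12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{cite}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{alg}[thm]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof\ \ }}
\newcommand{\finpf}{\hfill$\Box$\par\bigskip}
\newcommand{\E}{{\mathbf E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\conv}{\mbox{\rm conv}\,}
\newcommand{\cconv}{\overline{\mbox{\rm conv}}\,}

\begin{document}
\title{Three points with a noncompact convex hull}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Algorithms for circumcenters, means and medians in a Hadamard space typically move within the convex hull of finitely many data points. Gromov asked in 1993 whether the closure of such a hull must be compact. We show that it need not be, even for three points in a two-dimensional space with extendable geodesics. Indeed, every bounded separable Hadamard space embeds isometrically in the closed convex hull of three points. Any lower bound on curvature restores compactness. With no such bound, covering the hull of $k$ points by finitely many balls requires, in the worst case, a radius of $1-\Theta(1/\log k)$ times the circumradius. As an application, we exhibit a three-point hull on which the horospherical subgradient method has its usual convergence rate, while no deterministic algorithm based on local information has any rate at all.
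\end{abstract}
\medskip

\noindent{\bf Key words:} convex hull, Hadamard space, CAT(0), compactness, girth, circumcenter, subgradient method
\medskip

\noindent{\bf AMS Subject Classification:} 53C23, 52A55, 90C48, 65Y20

\section{Introduction}
We study the convex hull of a finite set $A$ in a Hadamard space, or in other words a complete CAT(0) space. Our motivation comes from optimization. Lewis, L\'opez-Acedo and Nicolae \cite{lewis} introduced a subgradient method for such spaces that is based on horoballs and needs no lower bound on curvature, an idea developed further in \cite{goodwin,kim,hirai}. When their method computes the circumcenter of $A$, each step follows a geodesic towards a point of $A$, so the iterates never leave the convex hull. Standard algorithms for means and medians behave in the same way \cite{bacak-means}. In Hilbert space, this observation reduces all such problems to finite dimensions. One might hope that in any Hadamard space it at least reduces them to a compact set.

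Whether it does is a well-known question of Gromov \cite[6.B$_1$(f)]{gromov}: in a Hadamard space, is the closed convex hull of a compact set compact? It suffices to consider finite sets \cite{kopecka}. For Banach spaces the answer is yes, by a classical theorem of Mazur. For Hadamard spaces, the property has served as a hypothesis in fixed point theory \cite{niculescu}, and the question appears in the survey \cite{bacak-survey}. The closest earlier work that we know is due to Basso, Krifon and Soultanis \cite{basso}. They give a counterexample in the larger class of spaces with a conical bicombing, and report the CAT(0) question as open even for three points. Hulls of small sets are known to be intricate, both in generic Riemannian manifolds \cite{lytchak} and in two-dimensional complexes \cite{lubiw}.

We answer Gromov's question in the negative. Our space is the Euclidean cone over a graph. In such a cone, the midpoint of two unit vectors at a small angle $2\theta$ differs from each of them by $\theta$ in direction, but only by about $\theta^2/2$ in length. If the $j$th generation of midpoints uses angles of order $1/j$, then the directions can travel infinitely far while the lengths stay away from zero. The difficulty is to keep this process going from a finite start. Each generation must be paired off among itself, these pairings create cycles in the graph, and nonpositive curvature forbids cycles shorter than $2\pi$. We find the room we need by doubling the population at each generation.

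Two ingredients have precedents. Cones over graphs of large girth appear in Kondo's work on expanders \cite{kondo}, following ideas of Gromov. Angles that are square-summable but not summable underlie Monod's bounded Hadamard space with no extreme points \cite{monod}. In that example, repeatedly writing a point as a midpoint leads to ever more points, whereas here it must always lead back to the same three.

The failure of compactness turns out to be as severe as possible. The closed convex hull of three points is always bounded and separable, and we prove that there is no other restriction on the Hadamard spaces it can contain. The unit ball of $\ell^2$ is one example. In the other direction, we prove that Gromov's question has a positive answer, regardless of dimension, whenever the curvature is bounded below. The proof involves the same comparison constant that governs the complexity of traditional subgradient methods \cite{zhang-sra,boumal,criscitiello}.

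Our main results, then, are the counterexample (Theorem \ref{main}), its universal form (Theorem \ref{universal}), and compactness under a lower curvature bound (Theorem \ref{positive}). We finish by returning to optimization. We determine how far from compact the hull of $k$ points can be, relative to the circumradius (Theorem \ref{cover}), and we show that the supporting rays used in \cite{lewis} cannot be replaced by any local oracle, even on the hull of three points (Theorem \ref{oracle}).

\section{Examples}
A {\em Hadamard space} is a complete geodesic metric space $(\M,d)$ in which the midpoint $x$ of every geodesic segment $[p,q]$ satisfies
\begin{equation} \label{cat}
\tfrac12 d^2(p,z) + \tfrac12 d^2(q,z) ~\ge~ d^2(x,z) + d^2(x,p) \qquad (z \in \M).
\end{equation}
Without completeness, the space is called CAT(0). Our general reference is \cite{bridson}. We write $B_r(z)$ for the closed ball with center $z$ and radius $r$.

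The {\em convex hull} $\conv A$ of a set $A \subset \M$ is the smallest geodesically convex set containing $A$. It is the union of the sets
\[
A_0 = A, \qquad A_{n+1} = \bigcup_{x,y \in A_n} [x,y] \qquad (n=0,1,2,\ldots).
\]
Its closure $\cconv A$ is also convex. If $A$ is compact then so is each $A_n$, and hence $\cconv A$ is separable. It is bounded too, because balls are convex.

\begin{exa}[Circumcenters] \label{circumcenter}
{\rm
For a nonempty finite set $A$, the function $\max_{a \in A} d(\cdot,a)$ has a unique minimizer, the {\em circumcenter}, and its minimum value is the {\em circumradius}. The algorithm of \cite[Section 7]{lewis} starts in $A$, and repeatedly moves part of the way towards a furthest point of $A$. Its $n$th iterate therefore lies in $A_n$.
}
\end{exa}

\begin{exa}[Compact hulls] \label{easy}
{\rm
The hull of two points is a segment. In a metric tree, the hull of a finite set is a finite union of segments. In a locally compact Hadamard space, every closed bounded set is compact. A counterexample thus needs at least three points, at least two dimensions, and at least one point with no compact neighborhood. Ours will have exactly these numbers.
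}
\end{exa}

\section{Cones}
By a {\em graph} we mean a space obtained by gluing closed intervals of positive length, the {\em edges}, at their endpoints. We denote its path metric by $\delta$. An {\em arc} is an injective path, and a {\em cycle} is a simple closed path. To {\em attach an arc} to a graph is to glue the ends of a new interval to two distinct points, subdividing edges if necessary.

\begin{defn}
{\rm
A graph is {\em admissible} if it is connected, each bounded subset meets only finitely many edges, and every cycle has length at least $2\pi$.
}
\end{defn}

In an admissible graph $\Gamma$, any arc of length at most $\pi$ is a geodesic, since together with a shortcut it would contain a cycle shorter than $2\pi$.

The {\em cone} over $\Gamma$ consists of the formal products $tu$, for $t \ge 0$ and $u \in \Gamma$, with all the points $0u$ identified to a single {\em apex} $o$. We call $u$ the {\em direction} of $tu \ne o$, and we identify $u$ with the point $1u$. The metric is given by
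\begin{equation} \label{cone}
d^2(su,tv) ~=~ s^2 + t^2 - 2st \cos\big(\min\{\pi,\delta(u,v)\}\big).
\end{equation}
An admissible graph is a complete CAT(1) space \cite[Examples II.1.15]{bridson}. The cone over a CAT(1) space is CAT(0), by Berestovskii's theorem \cite[Theorem II.3.14]{bridson}, and the cone over a complete space is complete \cite[Proposition I.5.9]{bridson}. Thus the cone over any admissible graph is a Hadamard space.

Formula (\ref{cone}) identifies the geodesics. If $\delta(u,v) \ge \pi$, then the segment $[su,tv]$ passes through the apex. Otherwise it lies in the cone over the geodesic from $u$ to $v$, which is isometric to a convex sector of the Euclidean plane. Plane trigonometry in that sector proves the following fact.

\begin{lem}[Chords] \label{chord}
In an admissible graph, consider an arc of length $2\theta < \pi$ with ends $u$ and $v$, and let $t>0$. For each point $w$ of the arc, the segment $[tu,tv]$ contains a point $sw$ with $s \ge t\cos\theta$. If $w$ is the midpoint of the arc, then $s = t\cos\theta$.
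\end{lem}

\section{The graph} \label{graph}
We build our graph from a circle by attaching arcs, always of length less than $\pi$ so that Lemma \ref{chord} applies. The arcs are attached in {\em rounds}: both ends of each arc lie in the graph as it stood before the round began. The first two rounds produce many well-separated points.

\begin{lem}[The seed] \label{seed}
Fix an integer $N \ge 2$, and let $\eta = \frac{5\pi}{16N}$. Starting from a circle of length $\frac{5\pi}{2}$, two rounds of arcs of length $\pi-\eta$ suffice to produce a finite admissible graph containing $N$ points whose mutual distances are at least $2\pi$.
\end{lem}

\pf
Mark $4N$ equally spaced points on the circle, so that the spacing is $2\eta$. In the first round, join each of the $2N$ opposite pairs by an arc. These arcs are pairwise disjoint. A cycle containing exactly one of them also contains half of the circle, so its length is $\pi - \eta + \frac{5\pi}{4} \ge 2\pi$. A cycle containing two or more of them also contains two stretches of the circle between distinct marks, so its length is at least $2(\pi-\eta) + 4\eta \ge 2\pi$. The resulting graph $G$ is therefore admissible.

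Let $P$ be the set of midpoints of these $2N$ arcs. A shortest path in $G$ between two points of $P$ contains two half-arcs and a stretch of the circle between distinct marks, so its length is at least $\pi+\eta$.

In the second round, divide $P$ into $N$ pairs, and join each pair by an arc. Again the new arcs are pairwise disjoint. Any new cycle therefore contains both a new arc and a path in $G$ between distinct points of $P$, so its length is at least $(\pi-\eta)+(\pi+\eta) = 2\pi$. Similarly, a shortest path between the midpoints of two new arcs contains two half-arcs and a path in $G$ between distinct points of $P$. These $N$ midpoints are thus at least $2\pi$ apart.
\finpf

The remaining rounds use shorter and shorter arcs, chosen greedily in the manner of Erd\H{o}s and Sachs \cite{erdos}. Fix an integer $m \ge 32$, and define
\[
\theta_j ~=~ \frac{8\pi}{j} \qquad (j = m,m+1,\ldots).
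\]
These angles lie in $(0,\frac{\pi}{4}]$ and their squares are summable, so
\begin{equation} \label{angles}
\sum_{j \ge m} \theta_j ~=~ +\infty \qquad \mbox{and} \qquad \gamma_m ~:=~ \prod_{j \ge m} \cos\theta_j ~>~ 0.
\end{equation}

\begin{alg}[Doubling] \label{doubling} \mbox{}\\
{\rm
Start with a set $L_m$ of $2^m$ isolated points. \\
For $j=m,m+1,\ldots$, carry out the following round.
\begin{itemize}
\item
Call a point of $L_j$ {\em available} while it is an end of fewer than eight arcs of this round.
\item
Repeat $2^{j+1}$ times: choose two available points that are not joined, in the graph built so far, by a path shorter than $2\pi$, and attach an arc of length $2\theta_j$ between them.
\item
Let $L_{j+1}$ be the set of midpoints of these $2^{j+1}$ arcs.
\end{itemize}
}
\end{alg}

\begin{lem} \label{room}
Every choice required by Algorithm \ref{doubling} is possible, and the resulting graph has no cycle shorter than $2\pi$.
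\end{lem}

\pf
Consider any step of round $j$. The set $L_j$ has $2^j$ points. The arcs attached so far in this round have fewer than $2^{j+2}$ ends, so fewer than $2^{j-1}$ points of $L_j$ are unavailable. Hence more than $2^{j-1}$ are available. Let $u$ be one of them.

Regard the current graph as having the half-arcs for its edges. Every edge has length at least $\theta_j$, and every vertex has degree at most $2+8 = 10$. A path from $u$ to another vertex that is shorter than $2\pi$ uses fewer than $2\pi/\theta_j = j/4$ edges. The number of vertices reached by such paths, counting $u$ itself, is at most
\[
\sum_{0 \le i < j/4} 10^i ~\le~ 2 \cdot 10^{j/4} ~=~ 2^{j+1}\Big(\frac58\Big)^{j/4} ~\le~ 2^{j-1},
\]
because $j \ge 32$. Some available point is therefore not reached, and we can join it to $u$. Any cycle that this creates contains a path between the two ends in the previous graph, so its length exceeds $2\pi$.
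\finpf

Now take the seed from Lemma \ref{seed} with $N=2^m$, and identify its $N$ separated points with the points of $L_m$ in the graph from Algorithm \ref{doubling}. Call the result $\Gamma_m$.

\begin{lem} \label{admissible}
The graph $\Gamma_m$ is admissible, it has no vertex of degree one, and the distance from the seed to $L_j$ tends to infinity with $j$.
\end{lem}

\pf
The graph arises from a circle by attaching arcs, so it is connected and has no vertex of degree one. A cycle contained in one of the two parts has length at least $2\pi$, by Lemmas \ref{seed} and \ref{room}. Any other cycle contains a path in the seed between distinct points of $L_m$, so it too has length at least $2\pi$. Finally, each edge outside the seed joins some $L_i$ to $L_{i+1}$ and has length $\theta_i$. Any path from the seed to $L_j$ thus has length at least $\theta_m + \cdots + \theta_{j-1}$, which tends to infinity by (\ref{angles}). Since each round is finite, bounded sets meet only finitely many edges.
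\finpf

\section{A noncompact hull}
A Hadamard space has the {\em geodesic extension property} if every geodesic segment is the initial part of a ray. This property is the standing assumption on the space in \cite{lewis}. Let $a_1,a_2,a_3$ be equally spaced points on the initial circle of $\Gamma_m$.

\begin{thm} \label{main}
The cone $\M$ over the graph $\Gamma_m$ is a separable two-dimensional Hadamard space with the geodesic extension property. For some $c>0$, we have
\[
B_c(o) ~\subset~ \conv\{a_1,a_2,a_3\},
\]
and this ball contains infinitely many points at mutual distance $2c$. In particular, the closed convex hull of the three points $a_1,a_2,a_3$ is not compact.
\end{thm}

\pf
By Lemma \ref{admissible}, the cone $\M$ is a Hadamard space. As a countable union of planar sectors, it is separable and two-dimensional.

Let $C = \conv\{a_1,a_2,a_3\}$. The three points divide the circle into arcs of length $\frac{5\pi}{6}$. By Lemma \ref{chord}, for every point $w$ of the circle, $C$ contains a point $sw$ with $s \ge \cos\frac{5\pi}{12}$. The ends of any arc of length $\pi$ in the circle are at distance $\pi$ in $\Gamma_m$, so the segment between the corresponding points of $C$ passes through the apex. Hence $o \in C$.

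Say that $C$ has {\em depth $t$} over a subset $G \subset \Gamma_m$ if it contains $sw$ whenever $w \in G$ and $0 \le s \le t$. We have shown that $C$ has depth $\cos\frac{5\pi}{12}$ over the circle. Suppose that $C$ has depth $t>0$ over $G$, and that $G'$ arises from $G$ by a round of arcs of length $2\theta < \pi$. Lemma \ref{chord}, applied in $\Gamma_m$, together with the fact that $o \in C$, shows that $C$ has depth $t\cos\theta$ over $G'$. Every point of $\Gamma_m$ appears after finitely many rounds, so $C$ has depth
\[
c ~=~ \cos\Big(\frac{5\pi}{12}\Big) \cos^2\Big(\frac{\pi-\eta}{2}\Big)\, \gamma_m ~>~ 0
\]
over the whole graph. In other words, $B_c(o) \subset C$.

The graph $\Gamma_m$ is unbounded, so it contains points $w_1,w_2,\ldots$ whose mutual distances are at least $\pi$. By (\ref{cone}), the points $cw_1,cw_2,\ldots$ are at mutual distance $2c$.

For the extension property, it suffices to prolong each segment slightly as a local geodesic \cite[Lemma II.5.8]{bridson}. A segment arriving at $o$ from direction $u$ continues in any direction $v$ with $\delta(u,v) \ge \pi$. A segment whose final part is radial and that ends elsewhere continues radially. Any other segment lies in the sector over an arc of length less than $\pi$. Since no vertex has degree one, we can lengthen that arc slightly, and continue the segment in the larger sector.
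\finpf

The maps $tu \mapsto \lambda tu$, for $\lambda>0$, multiply all distances by $\lambda$. Hence {\em every} bounded subset of $\M$ lies in the convex hull of three points. Stopping the construction early shows that even among locally compact spaces, where hulls are compact, there is no uniform bound on covering numbers, nor on the number of rounds of geodesics needed to approximate a hull.

\begin{cor}
There is a constant $c>0$ with the following property. For every integer $n>0$, some Hadamard space made of finitely many planar sectors has a three-point subset $A$, lying in a unit ball, whose convex hull contains $n$ points at mutual distance $2c$, each at distance at least $c$ from $A_n$.
\end{cor}

\pf
In $\Gamma_{32}$, choose points $w_1,\ldots,w_n$ at least $\pi$ from each other and at least $(n+1)\pi$ from the seed. Discard all the rounds after these points have appeared. This leaves a finite admissible graph, and decreases no distance. In the cone over that graph, the preceding proof shows that the hull of $A = \{a_1,a_2,a_3\}$ contains the points $cw_i$. By induction, each point of $A_n$ other than $o$ has direction within $n\pi$ of the seed. The result now follows from (\ref{cone}).
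\finpf

\subsection*{Discussion}
The space $\M$ is locally compact except at its apex, so it meets all three minimal requirements in Example \ref{easy}. Flatness of the sectors is not important. If we use sectors of the hyperbolic plane instead, Berestovskii's theorem gives a complete CAT($-1$) space. Lemma \ref{chord} then holds with $\tanh s$ and $\tanh t$ in place of $s$ and $t$, and the same induction shows that the hull contains a noncompact ball.

\section{Universality}
Theorem \ref{main} provides infinitely many radial segments in the hull, with directions as far apart as we wish. We next glue these segments to geodesics in an arbitrary space. We use Reshetnyak's theorem \cite[Theorem II.11.1]{bridson}: gluing two CAT(0) spaces along isometric complete convex subsets gives a CAT(0) space, in which both embed isometrically. That theorem does not suffice by itself, because the union of the target geodesics is not convex.

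\begin{thm} \label{universal}
Every bounded separable Hadamard space $\Y$ is isometric to a convex subset of the closed convex hull of three points in some Hadamard space.
\end{thm}

\pf
Choose a point $y_0$ and a dense sequence $y_1,y_2,\ldots$ in $\Y$, and let $r_i = d(y_0,y_i)$. Let $\M$ be the cone over $\Gamma = \Gamma_{32}$. Choose points $v_1,v_2,\ldots \in \Gamma$ at least $10\pi$ from each other and from the seed. By Theorem \ref{main}, for large $\lambda$ the hull of $A = \{\lambda a_1,\lambda a_2,\lambda a_3\}$ contains all the points $r_iv_i$.

\medskip
\noindent{\em Step 1: two overlapping spaces.}
For each $i \ge 1$, take a copy $\M_i$ of $\M$, and glue its segment $[o,r_iv_i]$ to the segment $[y_0,y_i]$ in $\Y$. The resulting space $\W$ is an increasing union of CAT(0) spaces, by Reshetnyak's theorem, so it is CAT(0). In $\W$ we write $o$ for the point $y_0$, which is the apex of every $\M_i$. In both $\M$ and $\W$ we write $|x| = d(o,x)$.

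We assign a {\em height} $h$ to each point other than $o$. In $\M$, let $h(tu) = \min_i \delta(u,v_i)$. In $\W$, let $h=0$ on $\Y$, and let $h(tu) = \delta(u,v_i)$ on $\M_i$. In both spaces, height is constant along any segment issuing from $o$.

Suppose that $x \in \M_i$ has height at least $\pi$, and that $x' \in \W \setminus \M_i$. The segment $[x,x']$ meets the glued segment at some point $sv_i$, and $[x,sv_i]$ passes through $o$. Hence $d(x,x') = |x|+|x'|$. Together with (\ref{cone}), this shows that both $\M$ and $\W$ have the property
\begin{equation} \label{gap}
|h(x)-h(x')| \ge \pi \quad \Rightarrow \quad d(x,x') = |x|+|x'|.
\end{equation}
In particular, along a segment that avoids $o$, any two heights differ by less than $\pi$.

Consider the subsets
\[
\W^- = \{o\} \cup \{x \in \W : h(x) \le 4\pi\}, \qquad
\M^+ = \{o\} \cup \{x \in \M : h(x) \ge \pi\}.
\]
A point $tu \in \M$ of height at most $4\pi$ satisfies $\delta(u,v_i) \le 4\pi$ for a unique index $i$. Call its copy in $\M_i$ its {\em twin}, and let $o$ be its own twin. Twinning is a bijection between the points of $\M$ and of $\W$ with heights in $[\pi,4\pi]$, and it preserves $|\cdot|$ and $h$. On these points it also preserves distances. This is clear for two points with the same index. For points $x,x'$ with different indices, the distance is $|x|+|x'|$ in both spaces: in $\M$ because their directions are at least $2\pi$ apart, and in $\W$ by the previous paragraph.

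\medskip
\noindent{\em Step 2: their union is CAT(0).}
Let $\Z$ be the union of $\W^-$ and $\M^+$, in which each point of $\M^+$ that has a twin is identified with it. For two points both in $\W^-$, or both in $\M^+$, we retain the existing distance, which is unambiguous by Step 1. For any other pair we define $d(x,x') = |x|+|x'|$. Property (\ref{gap}) continues to hold.

We claim that any four points of $\Z$ embed, with their distances preserved, in a CAT(0) space. List those other than $o$ in order of height, and break the list wherever consecutive heights differ by at least $\pi$. Within each resulting group, the heights differ by less than $3\pi$, so the group lies in $\W^-$ or in $\M^+$. Distances between groups are given by (\ref{gap}). Now take one copy of $\W$ or $\M$ for each group, and glue these copies together at $o$. This space is CAT(0), and the claim follows. In particular, $d$ is a metric on $\Z$.

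Next we join any two points $x,x' \in \Z$ by a geodesic. If $d(x,x') = |x|+|x'|$, we concatenate their segments to $o$. Otherwise, their heights differ by less than $\pi$. If $h(x) \le 2\pi$, then both points lie in $\W^-$, and the segment joining them in $\W$ avoids $o$, so its heights are less than $3\pi$ and it lies in $\W^-$. If $h(x) > 2\pi$, then in the same way both points, and the segment joining them in $\M$, lie in $\M^+$.

Inequality (\ref{cat}) involves just four points, so by our claim it holds in $\Z$. Thus $\Z$ is CAT(0), and its completion is a Hadamard space \cite[Corollary II.3.11]{bridson}. It contains $\Y \subset \W^-$ isometrically, and hence as a convex subset.

\medskip
\noindent{\em Step 3: the hull survives.}
Define $\phi \colon \M \to \Z$ to be the identity on $\M^+$, and to send each point of height at most $4\pi$ to its twin. Notice that $\phi(r_iv_i) = y_i$. The map $\phi$ is isometric on every segment issuing from $o$. It is also isometric on every segment avoiding $o$. Indeed, such a segment either lies in $\M^+$, or has all its heights less than $2\pi$, and in the second case the index $i$ is constant along it, by connectedness.

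Let $C$ be the convex hull of the three points $\phi(A)$ in $\Z$. In the proof of Theorem~\ref{main}, we reached the apex using segments in the cone over the initial circle. That cone lies in $\M^+$, where $\phi$ is isometric, so $o \in C$. It follows that $\phi^{-1}(C)$ is convex, because a segment between two of its points either avoids $o$ or is a union of segments issuing from $o$. Hence $\phi(\conv A) \subset C$. Thus $C$ contains every point $y_i$, and its closure contains $\Y$.
\finpf

\section{Curvature bounded below}
The spaces above have branching geodesics, and so no lower curvature bound. We now show that this feature is essential.

For $\kappa>0$, a Hadamard space has {\em curvature at least $-\kappa$} if, in every geodesic triangle, the distance from a vertex to a point on the opposite side is at least the corresponding distance in the comparison triangle in the plane of curvature $-\kappa$. In that plane, the Hessian of $\frac12 d^2(\cdot,z)$ on $B_R(z)$ is at most $\sqrt{\kappa}R\coth(\sqrt{\kappa}R) \le 1+\frac13\kappa R^2$. Hence the midpoint $x$ of any segment $[p,q] \subset B_R(z)$ satisfies
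\begin{equation} \label{lower}
\tfrac12 d^2(p,z) + \tfrac12 d^2(q,z) ~\le~ d^2(x,z) + \big(1+\tfrac13\kappa R^2\big)d^2(x,p).
\end{equation}

We use three facts about general Hadamard spaces, all found in \cite{sturm}. First, any four points satisfy
\begin{equation} \label{quad}
d^2(x,y') + d^2(x',y) ~\le~ d^2(x,y) + d^2(x',y') + d^2(x,x') + d^2(y,y').
\end{equation}
Second, a bounded random point $Y$ has a {\em barycenter} $b$, satisfying
\begin{equation} \label{variance}
\E\, d^2(z,Y) ~\ge~ d^2(z,b) + \E\, d^2(b,Y) \qquad \mbox{for all}~z.
\end{equation}
Third, the barycenters of two random points $Y$ and $Y'$ are at distance at most $\E\, d(Y,Y')$. Consequently, the barycenters of the probability measures on a compact set form a compact set. The comparison of two processes in the next proof adapts a technique from the theory of martingales in metric spaces \cite{christiansen}.

\begin{thm} \label{positive}
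In a Hadamard space with curvature bounded below, the closed convex hull of every compact set is compact.
\end{thm}

\pf
Suppose that the curvature is at least $-\kappa$. Let $A$ be a nonempty compact set of diameter $D$, and fix $a \in A$, so that $\cconv A \subset B_D(a)$. Define compact sets by letting $K_0 = A$, and letting $K_{n+1}$ consist of the barycenters of the probability measures on $K_n$. Fix $r>0$ and an integer $n>0$, and let $\zeta = 1+\frac43\kappa r^2$. We prove
\begin{equation} \label{approx}
d^2(x,K_{2n}) ~\le~ (\zeta-1)D^2 + \frac{\zeta D^4}{nr^2} \qquad (x \in \cconv A).
\end{equation}
Choosing first $r$ small and then $n$ large shows that $\cconv A$ is totally bounded, and hence compact.

The points obtained from $A$ by repeatedly taking midpoints are dense in $\cconv A$, so we may suppose that $x$ is one of them. Reversing its construction with fair coin tosses gives a random sequence $X_0 = x, X_1,\ldots,X_T$ in the hull, with $X_T \in A$, in which $X_t$ is the midpoint of the two equally likely (and possibly equal) values of $X_{t+1}$. The step length $s_t = d(X_t,X_{t+1})$ is known at time $t$.

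We divide the sequence into blocks, using stopping times $0 = \tau_0 \le \tau_1 \le \cdots$. If $\tau_i = T$, let $\tau_{i+1} = T$. If $\tau_i<T$ and $s_{\tau_i} > r$, let $\tau_{i+1} = \tau_i+1$. Otherwise, let $\tau_{i+1}$ be the first time $t > \tau_i$ at which $t=T$, or $s_t > r$, or $d(X_t,X_{\tau_i}) > r$. Write
\[
\xi_i = X_{\tau_i}, \qquad V_i = \sum_{\tau_i \le t < \tau_{i+1}} s_t^2,
\]
and let $\E_i$ denote expectation given the tosses up to time $\tau_i$. Summing (\ref{cat}) over a block gives, for any point $z$ known at time $\tau_i$,
\begin{equation} \label{up}
\E_i\, d^2(\xi_{i+1},z) ~\ge~ d^2(\xi_i,z) + \E_i V_i.
\end{equation}
Taking $z=a$ shows that $\sum_{i<2n} \E V_i \le D^2$. We also have
\begin{equation} \label{down}
\E_i\, d^2(\xi_{i+1},\xi_i) ~\le~ \zeta\, \E_i V_i.
\end{equation}
This is immediate for a block of one step. Any other block stays in $B_{2r}(\xi_i)$, so we can sum (\ref{lower}) with $z = \xi_i$.

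If $\tau_{2n} < T$, then among any two consecutive blocks of the first $2n$, at least one satisfies $d(\xi_i,\xi_{i+1}) > r$. Inequality (\ref{down}) therefore implies
\[
nr^2\, {\mathbf P}(\tau_{2n}<T) ~\le~ \sum_{i<2n} \E\, d^2(\xi_i,\xi_{i+1}) ~\le~ \zeta D^2.
\]
Define $Y_{2n} = \xi_{2n}$ if $\tau_{2n} = T$, and $Y_{2n} = a$ otherwise. Then $Y_{2n} \in A$, and
\[
\E\, d^2(\xi_{2n},Y_{2n}) ~\le~ \frac{\zeta D^4}{nr^2}.
\]

Working backwards, let $Y_i$ be the barycenter of $Y_{i+1}$, conditional on the tosses up to time $\tau_i$. Thus $Y_0 \in K_{2n}$. Inequalities (\ref{variance}) and (\ref{up}) give
\[
\E_i \big( d^2(\xi_i,Y_{i+1}) + d^2(\xi_{i+1},Y_i) \big) ~\ge~ 2d^2(\xi_i,Y_i) + \E_i\, d^2(Y_i,Y_{i+1}) + \E_i V_i.
\]
Bounding the left-hand side by (\ref{quad}), and then using (\ref{down}), we obtain
\[
d^2(\xi_i,Y_i) ~\le~ \E_i\, d^2(\xi_{i+1},Y_{i+1}) + (\zeta-1)\E_i V_i.
\]
Taking expectations and summing over $i<2n$ proves (\ref{approx}).
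\finpf

Theorems \ref{main} and \ref{positive} leave open the case of infinite-dimensional Hadamard manifolds whose curvature is unbounded on bounded sets.

\section{Circumcenters and subgradient methods}
We end with two consequences for the problems that motivated us. The first concerns Example \ref{circumcenter}. If a finite set $A$ has circumradius $\sigma>0$, then a single ball of radius $\sigma$ covers its h
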